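\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathsf E}
\newcommand{\bP}{\mathsf P}
\newcommand{\Ks}{\mathcal K^*_D}
\newcommand{\e}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\finproof}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{Dynamical delocalization for the Neumann-Poincar\'e operator
of random arrays of inclusions via resonant pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spectrum of the Neumann-Poincar\'e (NP) operator encodes the plasmonic resonances of metallic inclusions in a dielectric. When the inclusions are random and spread over the whole space, it has long been debated whether these resonances undergo Anderson localization. In dimension $d$ they interact like $|x|^{-d}$, which is exactly the rate at which the known proofs of localization stop. We consider arrays of independent inclusions in $\R^d$, $d\ge2$, among which small ellipsoids occur with some positive probability. We prove that dynamical localization fails, however dilute the array: on average, every positive moment of the position grows at least like a power of time, and even a logarithmic moment is unbounded. It follows that either the NP operator has continuous spectrum, or its eigenmodes have an infinite mean logarithmic moment. The key step shows that a resonant medium cannot screen the dipolar interaction.
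\end{abstract}

%%-----------------------------------------------------------------------
\section{Introduction}

A metallic particle that is small compared to the wavelength responds strongly to light at certain frequencies, at which the charges on its surface oscillate collectively. In the quasi-static approximation, these plasmonic resonances correspond to the spectrum of the Neumann-Poincar\'e operator $\Ks$ of the region $D$ filled by the metal. Since they are used to concentrate fields, a basic question is where the energy of a resonant field ends up.
\medskip

For a single smooth inclusion, $\Ks$ is compact and the energy stays in its eigenmodes~\cite{KPS}. A planar inclusion with a corner of angle $\theta<\pi$ has the essential spectrum $|\lambda|\le\frac12(1-\theta/\pi)$, as shown by Perfekt and Putinar~\cite{PP}. Bonnetier and Zhang~\cite{BZ} recovered this interval from the Poincar\'e variational operator, with Weyl sequences whose energy concentrates at the vertex. See~\cite{Perfekt} for the spectral type. Structures with many inclusions have been studied when they are periodic~\cite{BDT} or self-similar~\cite{Ruiz}.
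\medskip

Besides corners, the mechanism most often invoked for the concentration of fields is disorder. The hot spots of random metal-dielectric composites were attributed to Anderson localization of plasmons in~\cite{SSS}. Stockman, Faleev and Bergman~\cite{SFB} objected that strongly localized modes do not couple to light, so that not all modes can be of this kind. The problem is a borderline one. Anderson's argument~\cite{Anderson} requires interactions that decay faster than $|x|^{-d}$, and for lattice models with any faster power law, localization at strong disorder was proved by Aizenman and Molchanov~\cite{AM}. Two inclusions interact as dipoles, exactly like $|x|^{-d}$. For such interactions, Levitov~\cite{Levitov} predicted delocalization at any strength of the disorder, because an oscillator has the same chance of finding a resonant partner in each dyadic annulus around it. We know of no rigorous result, in either direction, for the NP operator of a random medium.
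\medskip

The purpose of this paper is to prove the dynamical form of Levitov's prediction for the NP operator itself, with no dipole approximation. We place an independent random inclusion in each cell of $\Z^d$, polarize the one at the origin, select a spectral interval, and let the state evolve under the unitary group generated by the NP operator. Let $p_t(n)$ be the mean energy found in the cell $n$ over a time of order $t$. Theorem~\ref{thm_dyn} states that, for large $t$,
\[
\sum_n|n|^p\,p_t(n)\;\ge\;t^{p^2/(26d^2)}\quad(0<p\le d),
\qquad
\sum_n\log^q(1+|n|)\,p_t(n)\;\ge\;c\log\log t,
\]
with an explicit exponent $q$. For a smooth spectral cut-off, all moments of order $p<d$ are finite at each time, so these bounds express transport and do not merely reflect the tail of the kernel. Theorem~\ref{thm_modes} draws the consequence for eigenmodes: if the spectrum in the interval is pure point, their mean logarithmic moment of order $q$ is infinite.

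We make two assumptions. The interval must avoid the essential spectrum of the individual inclusions, and thus the band created by their corners. Moreover, small ellipsoids that resonate in the interval must occur with positive probability. The array may be arbitrarily dilute, which is the analogue of arbitrarily strong disorder. Our bounds concern averages over the disorder. We do not prove that the operator has no eigenvalues, nor do we reach the growth rate $t^{p/d}$, both of which Levitov's picture suggests.
\medskip

Resonant pairs can be counted only if two distant particles still interact like $|x|^{-d}$ {\em through the surrounding medium}. This is the delicate point. At a resonant frequency the conductivity changes sign, elliptic estimates are lost, and the medium might screen the interaction. We show that it does not. The logarithm of the interaction is subharmonic in the spectral parameter, and at infinite spectral parameter the inclusions are invisible. This use of subharmonicity is modeled on Herman's lower bound for Lyapunov exponents~\cite{Herman}. Delocalization through rare resonances was first made rigorous, on trees, by Aizenman and Warzel~\cite{AW}. Averaged moments are the measure of delocalization used by Germinet, Klein and Schenker~\cite{GKS} for random Landau Hamiltonians, where large moments are shown to grow near at least one energy in each Landau band.
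\medskip

Section~2 introduces the operators and the random array. In Section~3 we estimate the interaction between two distant cells, from above and from below. In Section~4 we insert small ellipsoids in these cells, tune them to resonance, and prove the bounds on the moments. Section~5 deals with eigenmodes.

%%-----------------------------------------------------------------------
\section{The Neumann-Poincar\'e operator of a random array}

Let $d\ge2$, and let $\Gamma$ be the orthogonal projection of $L^2(\R^d,\C^d)$ onto the gradient fields. It is the Fourier multiplier $\xi\otimes\xi/|\xi|^2$. Off the diagonal, its kernel is $\Gamma(x-x')$, where
\begin{equation}\label{kernel}
\Gamma(x)=\frac1{|S^{d-1}|\,|x|^d}\Big(\mathrm{Id}-d\,\frac{x\otimes x}{|x|^2}\Big)
\end{equation}
is harmonic for $x\ne0$. For an open set $D$, we define
\[
T_D=\Gamma1_D\Gamma,\qquad A_D=1_D\Gamma1_D\quad\hbox{on }L^2(D,\C^d).
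\]
Acting on gradients, $T_D$ is the Poincar\'e variational operator of~\cite{BDT,BZ}. The two operators are self-adjoint, have their spectrum in $[0,1]$, and are unitarily equivalent off their kernels.

Suppose that $D$ is bounded and Lipschitz. Then $L^2(D,\C^d)$ is the orthogonal sum of $\nabla H^1_0(D)$, where $A_D=1$, of the divergence-free fields with zero normal trace, where $A_D=0$, and of the gradients of harmonic functions. For $v$ in the last space, $-\Gamma1_Dv$ is the gradient of the single layer potential of $v\cdot\nu$, and the jump relation gives
\[
(A_Dv)\cdot\nu=(1/2-\Ks)(v\cdot\nu).
\]
Thus $1/2-A_D$ is a self-adjoint realization of the NP operator, which still makes sense for infinitely many inclusions. As in~\cite{BZ}, we use the spectral variable $\beta=1/2-\lambda$.

\subsection{The array and the spreading of energy}

For $n\in\Z^d$, let $Q_n$ be the open unit cube centered at $n$, and $\chi_n$ its indicator function. We fix $\rho_0<1/2$ and consider
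\[
D=\bigcup_{n\in\Z^d}D_n,\qquad D_n\subset B(n,\rho_0),
\]
where the sets $D_n-n$ are independent, identically distributed Lipschitz open sets, possibly empty. We write $A=A_D$.

An ellipsoid is a set $a+MB$, where $B$ is the unit ball and $M$ is a symmetric positive definite matrix. The constant fields along its axes are eigenvectors of $A_{a+MB}$, and the corresponding eigenvalues are its depolarization factors. Let $J\subset(0,1)$ be an open interval. We assume the following.

\begin{itemize}
\item[(H1)] The spectral projection of $A_{D_0}$ on some neighborhood of $\overline J$ has finite expected rank.
\item[(H2)] There is an open set $\mathcal C$ of positive definite matrices, invariant under dilations and orthogonal conjugations, such that some $MB$ with $M\in\mathcal C$ has a depolarization factor in $J$. For some $c_0>0$, $\alpha\ge0$ and $0<\rho\le\rho_0/2$, the law of $D_0$ dominates the image under $(a,M)\mapsto a+MB$ of the measure
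\[
c_0\|M\|^\alpha\,da\,dM\quad\hbox{on}\quad\{|a|<\rho,\ M\in\mathcal C,\ \|M\|<\rho\}.
\]
\end{itemize}

For example, let $(a,M)$ be uniformly distributed among the ellipsoids contained in $B(0,\rho_0)$ whose aspect ratio is less than $k$. Then (H1) holds when $\overline J$ avoids $0$, $1/2$ and $1$, by the compactness of the NP operator and the continuity in $M$ noted in Section~2.2. Condition (H2) holds when $J$ meets the range of the depolarization factors, which exhausts $(0,1)$ as $k\to\infty$. A mixture of these laws, with weights that decrease fast enough in $k$, satisfies both conditions for {\em every} $J$ with closure in $(0,1)\setminus\{1/2\}$. One may also mix in any proportion less than one of empty cells, or of copies of a curvilinear polygon whose essential spectrum avoids $\overline J$.
\medskip

Let $\psi_{n,j}=|D_n|^{-1/2}1_{D_n}\mathbf e_j$, $1\le j\le d$, be the uniform polarizations of $D_n$ along the coordinate axes. They are zero if $D_n$ is empty. We fix a bounded Borel function $f$ equal to $1$ on $J$, and set
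\begin{equation}\label{def_p}
p_t(n)=\frac2t\int_0^\infty e^{-2s/t}\sum_{j=1}^d\E\|\chi_ne^{-isA}f(A)\psi_{0,j}\|^2\,ds,
\qquad \mathcal E_t(r)=\sum_{|n|\ge r}p_t(n).
\end{equation}
Throughout, $c$ and $C$ are positive constants that depend only on $d$, the law of $D_0$, $J$ and $f$.

Let $I\subset J$ be a compact interval and $\eta=1/t$. By Plancherel's formula,
\[
p_t(n)=\frac\eta\pi\int_\R\sum_j\E\|\chi_n(A-\beta-i\eta)^{-1}f(A)\psi_{0,j}\|^2\,d\beta .
\]
The operators $(A-\beta-i\eta)^{-1}(1-f(A))$ are uniformly bounded for $\beta\in I$. Hence
\begin{equation}\label{plancherel}
\eta\int_I\sum_j\sum_{|n|\ge r}\E\|\chi_n(A-\beta-i\eta)^{-1}\psi_{0,j}\|^2\,d\beta\;\le\;C\big(\mathcal E_t(r)+\eta\big).
\end{equation}

\subsection{Tunable ellipsoids}

Let $P=a+\sigma OMB$, where $\sigma>0$ and $O$ is orthogonal. The map
\begin{equation}\label{pullback}
v\mapsto(\sigma^d\det M)^{1/2}\,v(a+\sigma OM\,\cdot\,)
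\end{equation}
is unitary from $L^2(P,\C^d)$ onto $L^2(B,\C^d)$. It turns $A_P$ into the compression to $B$ of the multiplier $\zeta\otimes\zeta/|\zeta|^2$, with $\zeta=OM^{-1}\xi$. This operator does not depend on $a$ and $\sigma$, and it is real-analytic in $M$ for the operator norm.

\begin{lemma}\label{lem_ell}
There are an interval $I=[\beta_*-\delta,\beta_*+\delta]\subset J$, a unit vector $e_*\in\R^d$, a closed ball $U$, and a diffeomorphism $(s,\mu)\mapsto M(s,\mu)$ from $[\beta_*-2\delta,\beta_*+2\delta]\times U$ onto a compact subset of $\mathcal C$ with nonempty interior, with the following properties.
\begin{itemize}
\item[(i)] The number $s$ is a simple eigenvalue of $A_{M(s,\mu)B}$. The eigenvector is a constant real unit vector $e(s,\mu)$, which is smooth in $(s,\mu)$ and satisfies $|e(s,\mu)-e_*|\le1/20$.
\item[(ii)] The rest of the spectrum lies at distance at least $\delta$ from $I$.
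\end{itemize}
\end{lemma}

\pf The depolarization factors of the ellipsoid with semi-axes $r=(r_1,\dots,r_d)$ are (see~\cite{DiFratta})
\[
\beta_i(r)=\frac{r_1\cdots r_d}2\int_0^\infty\frac{du}{(r_i^2+u)\prod_j(r_j^2+u)^{1/2}} .
\]
They are real-analytic in $r$, and $\beta_i\ne\beta_j$ when $r_i\ne r_j$. Since they are exchanged by permutations of the axes, $\beta_1$ is not constant.

By Ferrers' theorem, the Newtonian potential of a polynomial density of degree $k$ on an ellipsoid is, in the interior, a polynomial of degree at most $k+2$; see~\cite{Shahgholian}. So the space $\mathcal V_k$ of gradients of harmonic polynomials of degree at most $k$ is invariant. The union of these spaces is dense among the gradients of harmonic functions.

The determinant of $A_{\mathrm{diag}(r)B}-\beta_1(r)$ on $\mathcal V_k/\mathcal V_1$ is real-analytic in $r$, and it does not vanish identically. Indeed, for $d\ge3$ the eigenvalue of the ball in degree $j$ is $j/(2j+d-2)$, which is strictly increasing in $j$. For $d=2$ the eigenvalues of an ellipse in degree $j$ are $\frac12\pm\frac12\big(\frac{r_1-r_2}{r_1+r_2}\big)^j$; see~\cite{KPS}. Consequently, for almost every $r$, the eigenvalue $\beta_1(r)$ is simple, $\beta_1(r)\ne1/2$ and $\nabla\beta_1(r)\ne0$. Such an eigenvalue is isolated, because the NP operator of an ellipsoid is compact.

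By (H2), we can choose such an $r$ with $\mathrm{diag}(r)\in\mathcal C$ and $\beta_*=\beta_1(r)\in J$. For $M$ near $\mathrm{diag}(r)$, this depolarization factor remains simple and isolated, and it can be taken as the first of a system of local coordinates.
\finproof

From now on, $I$ is the interval of Lemma~\ref{lem_ell}.

%%-----------------------------------------------------------------------
\section{The interaction between two distant cells}

For $z\notin[0,1]$, the field created by a source in the presence of the inclusions is given by the operator
\begin{equation}\label{def_W}
W_D(z)=z(z-T_D)^{-1}\Gamma=\Gamma-\Gamma1_D(A_D-z)^{-1}1_D\Gamma .
\end{equation}
This operator is equal to its transpose.

Let $t$ be large, and put
\[
\eta=1/t,\qquad R=t^{1/d},\qquad L=\log t,\qquad \mathcal Y=\{y\in\Z^d:\ R\le|y|<2R\}.
\]
For $y\in\mathcal Y$, we empty the cells $0$ and $y$, and call $D^y=D\setminus(D_0\cup D_y)$ what remains. For $x\in Q_0\cup Q_y$, define $\gamma(x):\C^d\to L^2(D^y,\C^d)$ by $\gamma(x)e=\Gamma(\cdot-x)e$. These maps are uniformly bounded, since $\dist(x,D^y)\ge1/2-\rho_0$. We set
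\begin{equation}\label{def_g}
g(x)=(A_{D^y}-z)^{-1}\gamma(x),\quad S(x,x')=-\gamma(x)^*g(x'),\quad w(x,x')=\Gamma(x-x')+S(x,x').
\end{equation}
The function $w$ is used on $Q_0\times Q_y$ only, where it is the kernel of $W_{D^y}(z)$. All three functions are harmonic in each space variable. We write $|g|=\max\|ge\|$ and $|w|=\max|e\cdot we'|$, and similarly for $S$, the maxima being over real unit vectors. The normalized interaction between the centers of the two cells is
\[
F(z)=t\;\hat y\cdot w(0,y)\hat y,\qquad \hat y=y/|y|.
\]

We now choose a measure on $I$. Let $\Sigma\subset\C$ be the polygon obtained from the rectangle $[-1,2]\times[-1,1]$ by removing the notch $\mathrm{int}(I)\times(0,1]$, so that $I$ is one of its sides. Let $\omega$ be the harmonic measure of the exterior of $\Sigma$, with pole at infinity. Then $\omega(I)>0$. The exterior has right angles at the endpoints of $I$, so the density of $\omega$ is bounded on a neighborhood of $I$ in $\partial\Sigma$.

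A {\em triple} is a choice of $(y,D^y,\beta)$, with $\beta\in I$. Quantities attached to a triple are evaluated at $z=\beta+i\eta$. We denote by $\bP$ and $\bE$ the probability and the expectation when $y$ is uniform in $\mathcal Y$, the inclusions have their given law, and $\beta$ has the law $\omega|_I/\omega(I)$, independently.

\subsection{Upper bounds}

The first estimate holds off the spectrum. Its proof follows the idea of Conlon, Giunti and Otto~\cite{CGO} for averaged bounds on Green functions.

\begin{lemma}\label{lem_HS}
Let $|z|\le3$, $\kappa=\dist(z,[0,1])>0$ and $r\ge4\sqrt d$. Then
\begin{equation}\label{HS}
\sum_{|n|\ge r}\E\|\chi_0W_D(z)\chi_n\|_{HS}^2\le C\kappa^{-2d-2}r^{-d},
\qquad
\frac1{\#\mathcal Y}\sum_{y\in\mathcal Y}\E|F(z)|^2\le C\kappa^{-2d-6}.
\end{equation}
\end{lemma}

\pf Write $W=W_D(z)$, so that $\|W\|\le|z|/\kappa$. The field $\nabla u=Wv$ satisfies
\[
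\mathrm{div}\big((z-1_D)\nabla u\big)=z\,\mathrm{div}\,v .
\]
Let $\mathcal H_s\subset L^2(B(0,s),\C^d)$ be the closed space of gradients of solutions to the homogeneous equation in $B(0,s)$. For any real cut-off function $\zeta$, we have
\[
\Big|\int(z-1_D)\zeta^2|\nabla u|^2\Big|\ge\kappa\int\zeta^2|\nabla u|^2 .
\]
Let $r/4\le s<s'\le r/2$ with $s'-s=r/(4d)$. Let $\nabla u\in\mathcal H_{s'}$, where $u$ has zero mean on $B(0,s')$. Testing the equation with $\zeta^2\overline u$ gives Caccioppoli's inequality
\[
\|\nabla u\|_{L^2(B(0,s))}\le C\kappa^{-1}r^{-1}\|u\|_{L^2(B(0,s'))}.
\]
The $j$-th positive Neumann eigenvalue of $B(0,s')$ is at least $cj^{2/d}r^{-2}$. So the restriction map $\mathcal H_{s'}\to\mathcal H_s$ has singular values at most $C\kappa^{-1}j^{-1/d}$, and its Schatten norm of order $2d$ is at most $C/\kappa$. We compose $d$ such maps. By H\"older's inequality for Schatten norms,
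\[
\|1_{B(0,r/4)}\,W\,1_{\R^d\setminus B(0,r/2)}\|_{HS}\le C\kappa^{-d-1}.
\]
There are at least $cr^d$ cells $Q_{n'}$ in $B(0,r/4)$. For each of them and each $|n|\ge r$, the cell $Q_{n'+n}$ lies outside $B(0,r/2)$. The first estimate follows by stationarity.

Let now $W'=W_{D^y}(z)$ and $b=z^{-1}1_{D_0\cup D_y}$. The resolvent identity reads $W-W'=WbW'=W'bW$. It remains true after compressing $W$ and $W'$ to $Q_0\cup Q_y$. As $b$ commutes with $\chi_0$, the compressed operators satisfy
\[
[W',\chi_0]=(1-W'b)\,[W,\chi_0]\,(1-bW').
\]
Since $\|W'b\|$ and $\|bW'\|$ are at most $1/\kappa$, we obtain $\|\chi_0W'\chi_y\|\le C\kappa^{-2}\|\chi_0W\chi_y\|$. The mean value property gives $|w(0,y)|\le C\|\chi_0W'\chi_y\|$. The second estimate now follows from the first one with $r=R$, because $\#\mathcal Y\ge ct$.
\finproof

Near the spectrum, we need the following quantities. With $\mathcal B_s=\overline B(0,s)\cup\overline B(y,s)$, let
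\[
\Lambda=\sup_{x,x'\in\mathcal B_{\rho_0}}|S(x,x')|,\qquad
N(r)=\sup_{x\in\mathcal B_{\rho_0}}\ \sum_{\min(|n|,|n-y|)<r}|\chi_ng(x)| .
\]

\begin{lemma}\label{lem_frac}
For $r\ge1$, we have $\bE\,\Lambda^{1/2}\le C$ and $\bE\,N(r)^{1/4}\le Cr^d$.
\end{lemma}

\pf We use two classical facts. First, the weak $L^1$ bound for Cauchy transforms of measures implies that, for any self-adjoint operator $A'$,
\[
\int_I|\langle v,(A'-\beta-i\eta)^{-1}v'\rangle|^{1/2}\,d\beta\le C\|v\|^{1/2}\|v'\|^{1/2}.
\]
Second, if $u$ is harmonic in an open set, the supremum of $|u|^{1/2}$ on a compact subset is at most a constant times $\int|u|^{1/2}$; see~\cite[\S9]{FS}. We apply these facts to the entries of $S$, which are harmonic in $(x,x')$. This gives $\int_I\Lambda^{1/2}d\beta\le C$ for every configuration.

Let $n\ne0,y$. Restricting the equation $(A_{D^y}-z)g(x)=\gamma(x)$ to $D_n$, we find
\[
(A_{D_n}-z)\chi_ng(x)=u_n(x,\cdot),\qquad
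u_n(x,x')=\Gamma(x'-x)-\int_{D^y\setminus D_n}\Gamma(x'-\cdot)\,g(x).
\]
The last term is harmonic on $(Q_0\cup Q_y)\times Q_n$, and its entries are matrix elements of the resolvent between uniformly bounded vectors. As above, $\int_I\sup|u_n|^{1/2}d\beta\le C$, the supremum being over $\mathcal B_{\rho_0}\times\overline B(n,\rho_0)$. By (H1), we also have
\[
\E\int_I\dist(\beta,\sigma(A_{D_n}))^{-1/2}\,d\beta\le C .
\]
The Cauchy-Schwarz inequality yields $\E\int_I\sup_x|\chi_ng(x)|^{1/4}d\beta\le C$. It remains to sum over $n$, and to recall that $\omega$ has a bounded density on $I$.
\finproof

\subsection{Absence of screening}

The next result says that, in geometric mean, the interaction at distance $R$ remains at least $cR^{-d}$ as $z$ approaches the spectrum.

\begin{proposition}\label{prop_screen}
There is a constant $C_0$ such that $\bE\log|F|\ge-C_0$ for all large $t$.
\end{proposition}

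\pf For each configuration, $F$ is holomorphic on the Riemann sphere minus $[0,1]$. By~(\ref{kernel}) and~(\ref{def_g}),
\[
|F(\infty)|=t\,|\hat y\cdot\Gamma(y)\hat y|\ge c .
\]
For $\eta\le1/2$, the segment $[0,1]-i\eta$ lies in the interior of $\Sigma$. Thus $\log|F(\cdot+i\eta)|$ is subharmonic near the closed exterior of $\Sigma$, and
\begin{equation}\label{jensen}
\log c\le\int_I\log|F(\beta+i\eta)|\,d\omega(\beta)+\int_{\partial\Sigma\setminus I}\log^+|F(\zeta+i\eta)|\,d\omega(\zeta).
\end{equation}
For $\zeta\in\partial\Sigma\setminus I$, we have $|\zeta+i\eta|\le3$ and $\dist(\zeta+i\eta,[0,1])\ge\frac12\dist(\zeta,[0,1])$. We average~(\ref{jensen}) over $y$ and over the configuration. By Lemma~\ref{lem_HS} and the concavity of the logarithm, the average of the last integral is at most
\[
C\int_{\partial\Sigma\setminus I}\big(1+|\log\dist(\zeta,[0,1])|\big)\,d\omega(\zeta).
\]
This integral is finite and does not depend on $t$.
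\finproof

%%-----------------------------------------------------------------------
\section{Construction of resonant pairs}

With $\alpha$ as in (H2), put $\ell=\alpha+d(d+3)/2$ and $q=6\ell+6d+2$. This section is devoted to the main result.

\begin{theorem}\label{thm_dyn}
Assume (H1) and (H2). Let $f$ be a bounded Borel function equal to $1$ on $J$, and define $p_t$ by~(\ref{def_p}).
\begin{itemize}
\item[(i)] For every $0<p\le d$ and all sufficiently large $t$,
\[
\sum_n|n|^p\,p_t(n)\ge t^{p^2/(26d^2)}.
\]
\item[(ii)] For all sufficiently large $t$,
\[
\sum_n\log^q(1+|n|)\,p_t(n)\ge c\log\log t .
\]
\end{itemize}
\end{theorem}

If $f\in C_c^\infty(0,1)$ and $p<d$, both sums are finite at each time. Indeed, we have $(A-z)^{-1}=-z^{-1}-z^{-2}1_DW_D(z)1_D$. So~(\ref{HS}) and the Helffer-Sj\"ostrand formula give $\mathcal E_t(r)\le C(1+t)^Cr^{-d}$.
\medskip

Given a triple, let $\E'$ denote the expectation over the two missing inclusions $D_0$ and $D_y$. We define
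\begin{align*}
X(r)&=\eta\,\E'\sum_{i\in\{0,y\}}\sum_j\sum_{|n-i|\ge r}\|\chi_n(A-z)^{-1}\psi_{i,j}\|^2,\\
Y&=\E'\sum_j\|\chi_y(A-z)^{-1}\psi_{0,j}\|^2 .
\end{align*}
From~(\ref{plancherel}), stationarity and the bound $\#\mathcal Y\ge c/\eta$, we get
\begin{equation}\label{XY}
\bE\,X(r)\le C(\mathcal E_t(r)+\eta),\qquad \bE\,Y\le C(\mathcal E_t(R)+\eta).
\end{equation}
We also set
\[
G=\max\Big(1,\ \sup_{x\in\mathcal B_{\rho/2}}|g(x)|\Big),\qquad h=\bE\log G .
\]
Note that $|g|\le Ct$ on $Q_0\cup Q_y$. The number $G$ measures how much the medium broadens the resonance of a small particle placed in one of the two cells. We show that if $G$ is large, the particle loses its energy to distant cells, and that otherwise it exchanges energy with a partner at distance $R$.

\subsection{Inserting two small ellipsoids}\label{sec_insert}

Let $H\ge H_0$, where $H_0$ is a large constant, and consider a triple with $\Lambda\le H^4$. Put $\sigma=H^{-3}$. For $i\in\{0,y\}$, suppose that a point $x_i\in\overline B(i,3\rho/4)$ and an orthogonal matrix $O_i$ have been chosen. They may depend on the triple. We fill the two empty cells with the ellipsoids
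\[
P_i=a_i+\sigma O_iM(s_i,\mu_i)B,\qquad|a_i-x_i|<\sigma .
\]
They satisfy $P_i\subset B(x_i,C\sigma)\subset B(i,\rho)$. The symmetric matrix of $P_i$ is $\sigma O_iMO_i^T\in\mathcal C$. By (H2), the law of $(D_0,D_y)$ therefore dominates $c\sigma^{2\ell}$ times the law of $(P_0,P_y)$ for uniformly distributed parameters $(a_i,s_i,\mu_i)$.

Let $P=P_0\cup P_y$, and let $\phi_i=|P_i|^{-1/2}1_{P_i}O_ie(s_i,\mu_i)$, so that $A_{P_i}\phi_i=s_i\phi_i$. The field $\phi_0$ is a unit vector in the span of the $\psi_{0,j}$. Hence $X(r)$ and $Y$ can be bounded from below by means of
\[
u=(A_{D^y\cup P}-z)^{-1}\phi_0 .
\]
Write $v=u|_P$. Eliminating the restriction of $u$ to $D^y$, we find
\begin{equation}\label{schur}
u|_{D^y}=-\mathcal Gv,\qquad \mathcal Gv=\int_Pg(x)v(x)\,dx,\qquad
(A_{P_0}\oplus A_{P_y}+V-z)v=\phi_0 .
\end{equation}
Here $V$ is the integral operator with kernel $S$ on $P_0\times P_0$ and $P_y\times P_y$, with kernel $w$ on $P_0\times P_y$, and with the transposed kernel on $P_y\times P_0$. It satisfies
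\begin{equation}\label{V}
\|V\|\le C\sigma^d(1+\Lambda)\le CH^{-2},\qquad \im\langle v',Vv'\rangle=-\eta\|\mathcal Gv'\|^2\quad\hbox{for all }v' .
\end{equation}

We use this construction in two ways, indexed by the number $k$ of {\em tuned} ellipsoids.
\begin{itemize}
\item[$k=2$:] Both are tuned, meaning that $s_0$ and $s_y$ range over $[\beta-\delta,\beta+\delta]$.
\item[$k=1$:] Only $P_0$ is tuned, while $s_y$ ranges over $[\beta+\delta/2,\beta+\delta]$.
\end{itemize}
Let $\Pi$ be the orthogonal projection onto the span of the tuned $\phi_i$. It commutes with $A_{P_0}\oplus A_{P_y}$. By Lemma~\ref{lem_ell} and~(\ref{V}), the compression of $A_{P_0}\oplus A_{P_y}+V-z$ to $\ker\Pi$ has an inverse $Z$ with $\|Z\|\le C$. We extend $Z$ by zero, and define on the range of $\Pi$
\begin{equation}\label{def_m}
\Phi=1-ZV,\qquad m=\mathrm{diag}(s_i-z)+\Pi(V-VZV)\Pi=\mathrm{diag}(s_i-z)+O(H^{-2}).
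\end{equation}
In the basis $(\phi_i)$, $m$ is a complex symmetric $k\times k$ matrix. A direct computation gives $(A_{P_0}\oplus A_{P_y}+V-z)\Phi=m$. With~(\ref{V}), it follows that
\begin{equation}\label{im_m}
-\im\langle\phi,m\phi\rangle=\eta\big(\|\Phi\phi\|^2+\|\mathcal G\Phi\phi\|^2\big)\quad\hbox{for }\phi\in\mathrm{ran}\,\Pi .
\end{equation}
In particular $m$ is invertible, $v=\Phi m^{-1}\phi_0$ and $\Pi v=m^{-1}\phi_0$.

\begin{lemma}\label{lem_tune}
Let $0<\e\le\delta/2$. Let $\Psi\ge0$ be a function of $(D_0,D_y)$. Suppose that $\Psi(P_0,P_y)\ge\Psi_0$ whenever $|\re m_{ii}|\le\e$ for all tuned indices $i$. Then
\[
\E'\Psi\ge cH^{-6\ell}\e^k\Psi_0 .
\]
\end{lemma}

\pf We transport all operators to two copies of $L^2(B,\C^d)$ by~(\ref{pullback}). By the interior estimates for harmonic functions, the gradients of $S$ and $w$ are at most $C(1+\Lambda)$ when both variables lie in $\mathcal B_\rho$. So $A_{P_i}$, $\phi_i$ and $V$ are Lipschitz functions of $(s_0,s_y)$, with constant $C$. The same then holds for $Z$ and $m$.

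Fix all parameters except the tuned $s_i$. By~(\ref{def_m}), the map $(s_i)\mapsto(\re m_{ii})$ differs from $(s_i-\beta)$ by at most $\delta/2$. By Brouwer's theorem, its image contains $[-\delta/2,\delta/2]^k$. Since the map is Lipschitz, the preimage of $[-\e,\e]^k$ has measure at least $c\e^k$. We conclude by integrating over the other parameters, and recalling that $\sigma^{2\ell}=H^{-6\ell}$.
\finproof

\subsection{Controlling the broad resonances}

\begin{proposition}\label{prop_broad}
Let $H\ge H_0$ and let $t$ be large. With $H'$ ranging over $H,2H,4H,\dots$, we have
\[
\bP(\log G\ge H)\le CH^{-2}+C\sum_{H'}(H')^{6\ell}\,\mathcal E_t\big(e^{H'/(5d)}\big).
\]
\end{proposition}

\pf Consider a triple with $\log G\ge H$. We first select points near which $g$ is almost constant. For $(x,x')\in Q_0\times Q_y$, put $\tilde g(x,x')=\max(|g(x)|,|g(x')|)$. Start from a pair of points of $\mathcal B_{\rho/2}$ at which $\tilde g=G$. As long as $\tilde g$ can be more than doubled by moving each point a distance at most $(\log\tilde g)^{-2}$, make such a move. The process stops because $g$ is bounded. The total displacement is at most $\sum_{j\ge0}(H+j\log2)^{-2}\le\rho/4$. We obtain points $x_0,x_y$ such that
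\[
g_*:=\tilde g(x_0,x_y)\ge G,\qquad |g|\le2g_*\ \hbox{ on the balls }B\big(x_i,(\log g_*)^{-2}\big).
\]
The two cells play symmetric roles in $X(r)$, so we may assume that $|g(x_0)|=g_*$.

Choose $H'\in\{H,2H,\dots\}$ with $H'\le\log g_*<2H'$, and put $r=e^{H'/(5d)}$. Note that $H'\le2L$. We claim that at least one of the following holds:
\begin{equation}\label{alt}
\Lambda>(H')^4,\qquad N(r)>(H')^8r^{4d},\qquad X(r)\ge c(H')^{-6\ell}.
\end{equation}

Assume that the first two fail. We apply Section~\ref{sec_insert} with $H'$ in place of $H$ and $k=1$. We choose $O_0$ such that $\|g(x_0)O_0e_*\|=g_*$, and $O_y$ arbitrarily. The gradient estimate for harmonic functions gives, on $P_0$,
\[
|g(x)-g(x_0)|\le C\sigma(\log g_*)^2g_*\le Cg_*/H' .
\]
Moreover $\|\mathcal G\|\le C\sigma^{d/2}g_*$ and $\|\Phi\phi_0-\phi_0\|\le C(H')^{-2}$. Therefore
\begin{equation}\label{leak}
c\,\sigma^{d/2}g_*\le\|\mathcal G\Phi\phi_0\|\le C\sigma^{d/2}g_* .
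\end{equation}
The part of $\mathcal G\Phi\phi_0$ carried by the cells $|n|<r$ has norm at most $C\sigma^{d/2}N(r)$, and
\[
N(r)\le(H')^8e^{4H'/5}\le(H')^8e^{-H'/5}g_* .
\]
For $H_0$ large, the lower bound in~(\ref{leak}) thus holds for the part carried by the cells $|n|\ge r$.

Put $\e=\eta\sigma^dg_*^2$. Since $\sigma^dg_*^2\ge1$, (\ref{im_m}) and~(\ref{leak}) give $c\e\le|\im m|\le C\e$. By~(\ref{def_m}), this implies $\e\le C(\eta+(H')^{-2})\le\delta/2$. When $|\re m|\le\e$, we have $|m|\le C\e$. As $u|_{D^y}=-m^{-1}\mathcal G\Phi\phi_0$, we then obtain
\[
\eta\sum_{|n|\ge r}\|\chi_nu\|^2\ge c\,\frac{\eta\sigma^dg_*^2}{\e^2}=\frac c\e .
\]
Lemma~\ref{lem_tune} gives the third alternative in~(\ref{alt}), and the claim is proved.

For each fixed $H'$, the first two events in~(\ref{alt}) have probability at most $C(H')^{-2}$, by Lemma~\ref{lem_frac} and Markov's inequality. The third has probability at most $C(H')^{6\ell}(\mathcal E_t(r)+\eta)$, by~(\ref{XY}). For $H'\le2L$ and $t$ large, $\eta(H')^{6\ell}\le(H')^{-2}$. Summing over $H'$ completes the proof.
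\finproof

\subsection{Pairing the narrow resonances}

\begin{proposition}\label{prop_narrow}
For large $t$, we have $\mathcal E_t(R)\ge cL^{1-q}e^{-4h}-C\eta$.
\end{proposition}

\pf By Proposition~\ref{prop_screen}, the random variable $\log(|F|/G^2)$ has mean at least $-C_0-2h$. It is at most $3L$, since $|F|\le Ct^2$. It is therefore at least $-C_0-2h-1$ with probability at least $(3L+C_0+2h+1)^{-1}$. This is at least $c/L$, because $h\le\log(Ct)$. On the other hand, $\bP(\Lambda>L^4)\le CL^{-2}$ by Lemma~\ref{lem_frac}. So the triples that satisfy
\begin{equation}\label{good}
|F|\ge c\,e^{-2h}G^2,\qquad\Lambda\le L^4
\end{equation}
have probability at least $c/L$. In view of~(\ref{XY}) and of the value of $q$, it suffices to show that for each of them
\begin{equation}\label{goal}
Y\ge cL^{-6\ell-6d}e^{-4h}.
\end{equation}

Fix such a triple. We have $|w(0,y)|\ge\eta|F|\ge ct^{-3}$, while $|w|\le CL^4$ on $\overline B(0,\rho_0)\times\overline B(y,\rho_0)$. Start from the pair $(0,y)$. As long as $|w|$ can be more than doubled by moving each point a distance at most $L^{-2}$, make such a move. There are at most $CL$ moves. We reach points $x_i\in B(i,\rho/4)$ such that
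\[
w_*:=|w(x_0,x_y)|\ge\eta|F|,\qquad|w|\le2w_*\ \hbox{ on }B(x_0,L^{-2})\times B(x_y,L^{-2}).
\]
We apply Section~\ref{sec_insert} with $H=L$ and $k=2$. We choose $O_0$ and $O_y$ such that
\[
|O_0e_*\cdot w(x_0,x_y)O_ye_*|=w_* .
\]

We first estimate the off-diagonal entry $\tau=m_{0y}$. On $P_0\times P_y$, the gradient estimate gives $|w-w(x_0,x_y)|\le Cw_*/L$. Together with $|e(s,\mu)-e_*|\le1/20$, this shows that $|\langle\phi_0,V\phi_y\rangle|$ is comparable to $\sigma^dw_*$.

Let $V'$ be the part of $V$ that couples $P_0$ and $P_y$, so that $\|V'\|\le C\sigma^dw_*$. If $V$ is replaced by $V-V'$, then $VZV$ becomes block diagonal. By the resolvent identity, this changes $VZV$ by at most $C\|V\|\,\|V'\|$. So the contribution of $VZV$ to $\tau$ is $O(L^{-2}\sigma^dw_*)$, and
\begin{equation}\label{tau}
c\,\sigma^dw_*\le|\tau|\le C\sigma^dw_* .
\end{equation}

Next, $P\subset\mathcal B_{\rho/2}$, so that $\|\mathcal G\|\le CG$. By~(\ref{im_m}) and~(\ref{def_m}), we have $|\im m_{ii}|\le C\min(\eta G^2,L^{-2})$. Put
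\[
\e=\max\big(\sigma^dw_*,\ \min(\eta G^2,L^{-2})\big)\le CL^{-2}.
\]
When $|\re m_{00}|\le\e$ and $|\re m_{yy}|\le\e$, all the entries of $m$ are at most $C\e$ in modulus. Since $\Pi v=m^{-1}\phi_0$, we then have
\[
\|\chi_yu\|\ge|\langle\phi_y,m^{-1}\phi_0\rangle|=\frac{|\tau|}{|\det m|}\ge c\,\frac{\sigma^dw_*}{\e^2}.
\]
Lemma~\ref{lem_tune} yields $Y\ge cL^{-6\ell}(\sigma^dw_*/\e)^2$. Finally, by~(\ref{good}),
\[
\frac{\sigma^dw_*}\e\ge\min\Big(1,\frac{\sigma^d|F|}{G^2}\Big)\ge cL^{-3d}e^{-2h}.
\]
This proves~(\ref{goal}).
\finproof

\subsection{Proof of Theorem~\ref{thm_dyn}}

We begin with (ii), and call $\mathcal M$ the sum on its left-hand side. By Markov's inequality, $\mathcal E_t(e^{H/(5d)})\le C\mathcal MH^{-q}$. Since $q\ge6\ell+2$, Proposition~\ref{prop_broad} gives
\[
\bP(\log G\ge H)\le C(1+\mathcal M)H^{-2}\quad\hbox{for }H\ge H_0 .
\]
Integrating in $H$, we get $h\le C(1+\mathcal M)$. Proposition~\ref{prop_narrow} then shows that, for large $t$,
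\[
\mathcal M\ge cL^q\,\mathcal E_t(R)\ge cL\,e^{-C(1+\mathcal M)}-1 .
\]
This forces $\mathcal M\ge c\log L$.
\medskip

For (i), we let the constants depend on $p$. Suppose that the inequality fails at some large $t$, and put $H=pL/(5d)$. For $H'\ge H$, Markov's inequality gives
\[
\mathcal E_t\big(e^{H'/(5d)}\big)\le t^{p^2/(26d^2)}e^{-pH'/(5d)}\le e^{-pH'/(130d)} .
\]
By Proposition~\ref{prop_broad}, $\bP(\log G\ge H)\le CL^{-2}$. As $G\le Ct$, we deduce that $h\le H+1$. Proposition~\ref{prop_narrow} now gives
\[
\sum_n|n|^p\,p_t(n)\ge t^{p/d}\big(cL^{1-q}t^{-4p/(5d)}-C/t\big)\ge t^{p/(6d)} ,
\]
where we used $p\le d$. Since $p/(6d)>p^2/(26d^2)$, this is a contradiction.
\finproof

Part (i) remains true if $\|M\|^\alpha$ is replaced in (H2) by $\exp(-\alpha\log^2\|M\|)$, as for log-normally distributed particle sizes. The factor $H^{-6\ell}$ in Lemma~\ref{lem_tune} becomes $\exp(-C\log^2H)$, which does not affect the last argument.

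%%-----------------------------------------------------------------------
\section{Consequences for the eigenmodes}

By ergodicity, either $A$ almost surely has some continuous spectrum in $J$, or its spectrum in $J$ is almost surely pure point. In the second case, let $\Pi_\beta$ be the eigenprojections, and put
\[
\mathcal L(n)=\E\sum_{\beta\in J}\|\chi_n\Pi_\beta\chi_0\|_{HS}^2 .
\]
If the eigenvalues are simple, with normalized eigenmodes $u_\beta$, the summand is $\|\chi_0u_\beta\|^2\|\chi_nu_\beta\|^2$. Thus $\mathcal L$ is the mean profile of an eigenmode seen from the origin. Its second moment corresponds to the localization length of Bellissard, van Elst and Schulz-Baldes~\cite{BES}, whose trace per unit volume we use below.

\begin{theorem}\label{thm_modes}
Assume (H1) and (H2). If the spectrum of $A$ in $J$ is almost surely pure point, then
\[
\sum_n\mathcal L(n)<\infty\qquad\hbox{and}\qquad\sum_n\log^q(1+|n|)\,\mathcal L(n)=\infty .
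\]
\end{theorem}

\pf We extend all operators by zero to $L^2(\R^d,\C^d)$. Consider uniformly bounded random operators $K$ that are covariant under lattice translations, and put
\[
\tn K^2=\E\|K\chi_0\|_{HS}^2=\sum_n\E\|\chi_nK\chi_0\|_{HS}^2 .
\]
Stationarity gives $\tn{K^*}=\tn K$. Hence multiplication on either side by a covariant contraction does not increase this norm.

Let $A^0=\bigoplus_nA_{D_n}$. By~(\ref{kernel}), $\tn{A-A^0}<\infty$. Duhamel's formula gives
\[
\tn{e^{isA}-e^{isA^0}}\le|s|\,\tn{A-A^0}.
\]
Take a smooth function $\varphi$ equal to $1$ on $J$, with compact support in the neighborhood given by (H1). Then $\tn{\varphi(A^0)}<\infty$, and Fourier inversion shows that $\tn{\varphi(A)}<\infty$. Consequently
\[
\sum_n\mathcal L(n)=\tn{1_J(A)}^2<\infty .
\]

Now let $K_s=e^{-isA}1_J(A)$. For $\xi\in\R^d$, let $U_\xi=\sum_ne^{i\xi\cdot n}\chi_n$. Conjugation by $U_\xi$ preserves covariance, and we set
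\[
b_\xi(s)^2=\tn{U_\xi K_sU_\xi^*-K_s}^2=\sum_n|e^{i\xi\cdot n}-1|^2\,\E\|\chi_nK_s\chi_0\|_{HS}^2 .
\]
The identity $K_s=K_{s+s'}K_{s'}^*$ implies that
\begin{equation}\label{subadd}
b_\xi(s)^2\le2b_\xi(s+s')^2+2b_\xi(s')^2 .
\end{equation}
Almost surely, the series $K_s\chi_0=\sum_\beta e^{-is\beta}\Pi_\beta\chi_0$ converges in Hilbert-Schmidt norm, uniformly in $s$. So the time average of $\|(U_\xi-1)K_s\chi_0\|_{HS}^2$ is $\sum_\beta\|(U_\xi-1)\Pi_\beta\chi_0\|_{HS}^2$. We average~(\ref{subadd}) over $s'$ and use dominated convergence, to obtain
\[
b_\xi(s)^2\le4\sum_n|e^{i\xi\cdot n}-1|^2\,\mathcal L(n)\qquad\hbox{for all }s .
\]

The mean of $|e^{i\xi\cdot n}-1|^2$ over the directions of $\xi$ is comparable to $\min(1,|\xi|^2|n|^2)$. Therefore the integral
\[
\int_{|\xi|<1}|e^{i\xi\cdot n}-1|^2\,\log^{q-1}(e/|\xi|)\,\frac{d\xi}{|\xi|^d}
\]
is comparable to $\log^q(1+|n|)$, uniformly for $n\in\Z^d$. We integrate the previous inequality against this weight, and find
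\[
\sup_s\sum_n\log^q(1+|n|)\,\E\|\chi_nK_s\chi_0\|_{HS}^2\le C\sum_n\log^q(1+|n|)\,\mathcal L(n).
\]
The nonzero fields $\psi_{0,j}$ are orthonormal and supported in $Q_0$. So the left-hand side is at least $\sum_n\log^q(1+|n|)\,p_t(n)$ for every $t$, with $f=1_J$. By Theorem~\ref{thm_dyn}, it is infinite.
\finproof

%%-----------------------------------------------------------------------
\end{document}
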